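# Vizing's theorem on bounded-degree graphs in optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed Δ, we show that an n-vertex simple graph of maximum degree Δ can be properly edge-colored with Δ+1 colors in O(log n) deterministic LOCAL rounds, in O(log log n) randomized LOCAL rounds, and in O(n) deterministic sequential time. All three bounds are optimal for Δ ≥ 3.

## 1. Introduction

Vizing [19] proved that every simple graph of maximum degree Δ has a proper (Δ+1)-edge-coloring. We study how fast one can be found when Δ is fixed.

**Previous results.** Bernshteyn and Dhawan [5] gave a randomized O(n)-time sequential algorithm. The best deterministic bound for fixed Δ ≥ 4 was O(n log n), due to Gabow et al. [14]. Assadi et al. greatly improved the dependence on Δ in both settings [2, 3], but their deterministic bound keeps the factor log n.

In the LOCAL model, improving on Bernshteyn [4] and Christiansen [11], Bernshteyn and Dhawan obtained Õ(log⁵ n) deterministic rounds and O(log² n) randomized rounds. They asked whether O(log n) deterministic rounds, or o(log n) randomized rounds, suffice. An O(log n) bound was known for 3Δ/2 colors [8]. Recently Bourreau, Brandt and Narayanan [7] achieved O(log n) rounds with Δ+1 colors on *bipartite* graphs, and left general graphs open.

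**Theorem 1.** For every fixed Δ, a proper (Δ+1)-edge-coloring of any n-vertex simple graph of maximum degree Δ can be computed

1. in O(log n) rounds of deterministic LOCAL;
2. in O(log log n) rounds of randomized LOCAL, with probability 1 − 1/poly(n);
3. in O(n) deterministic sequential time.

| General graphs, fixed Δ | Previous | Theorem 1 | Lower bound (Δ ≥ 3) |
|---|---|---|---|
| Deterministic LOCAL | Õ(log⁵ n) [5] | O(log n) | Ω(log n) [9] |
| Randomized LOCAL | O(log² n) [5] | O(log log n) | Ω(log log n) [9] |
| Deterministic sequential | O(n log n) [14] | O(n) | Ω(n) |

This answers all parts of the question of Bernshteyn and Dhawan, as well as Question 1 of [7]. Our hidden constants grow much faster than polynomially in Δ, so the theorem does not supersede earlier bounds for large Δ.

**Method.** We remove one color class at a time. When k colors remain, call a vertex *tight* if it has k uncolored edges. As in [7] and in Csóka, Lippner and Pikhurko [12], we keep tight vertices far apart.

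In a non-bipartite graph, odd sets with few outgoing edges obstruct this. We contract such sets, in the spirit of Seymour [18], and color their interiors afterwards using the Goldberg–Seymour theorem. That theorem does not apply to a set containing a tight vertex. The main new step, Lemma 7, overcomes this by letting a contracted vertex see one color twice. Because the original graph is simple, this repetition can be passed down through the nested contractions until it disappears.

## 2. Preliminaries

Throughout, G is the input graph, and *bounded* means bounded by a function of Δ. Multigraphs are finite and loopless. We write e(U) for the number of edges inside U, and e(U,U′) for the number between disjoint sets U and U′. A vertex set is *odd* if its size is odd, and *connected* if it induces a connected subgraph.

A vertex set is *s-sparse* if its elements are pairwise at distance at least s. Equivalently, no connected set of at most s vertices contains two of them. If the maximum degree is at most d, then at most (d+1)^s vertices lie within distance s of a given vertex.

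We use the following results.

- **Goldberg–Seymour theorem** (Chen, Jing and Zang [10]). A multigraph of maximum degree at most k−1 in which 2e(U) ≤ k(|U|−1) for every odd set U has a proper k-edge-coloring.
- **Sinkless orientation** (Ghaffari and Su [15]). A graph of minimum degree at least 3 can be oriented without sinks in O(log n) deterministic rounds, or in O(log log n) randomized rounds with high probability.
- **Shortest augmenting paths** (Hopcroft and Karp [17]). In any graph, augmenting a matching along a maximal family of disjoint shortest augmenting paths increases the length of a shortest augmenting path.

### Fast algorithms

An *auxiliary multigraph* is a multigraph of bounded degree whose vertices are hosted by vertices of G. Each host holds boundedly many of them, and adjacent vertices have hosts at bounded distance. An algorithm is *fast* if it consists of boundedly many steps of the following kinds, each on an auxiliary multigraph.

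- **(A)** Compute a function of bounded-radius neighborhoods, breaking ties by identifiers.
- **(B)** Properly color the vertices with one more color than the maximum degree.
- **(C)** Orient the edges so that each vertex of degree g has out-degree at least ⌊g/3⌋.

**Lemma 2.** A fast algorithm can be implemented within each of the three bounds of Theorem 1.

*Proof.* Step (A) takes O(1) rounds and step (B) takes O(log* n) rounds [16]. In the randomized model we use random identifiers.

For (C), first orient pairs of parallel edges oppositely and discard them, until the graph is simple. Split each vertex into vertices of degree 3 and at most two vertices of degree 1. Glue a new K₄ onto each vertex of degree 1. A sinkless orientation of the resulting graph gives (C).

Sequentially, each step takes O(n) time: use greedy coloring for (B) and an Euler trail decomposition for (C). ∎

Given a locally recognizable family of connected subgraphs of bounded size, a fast algorithm finds a maximal disjoint subfamily. It colors their intersection graph and processes the color classes in turn. We use this without further comment.

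The next lemma selects well-separated representatives. Sinkless orientation is used for a similar purpose in [7].

**Lemma 3.** For all d and s there is N(d,s) with the following property. In an auxiliary multigraph of maximum degree at most d, let A₁, A₂, … be vertex sets of bounded diameter, each of size at least N(d,s). Suppose each vertex lies in at most d of the sets. Then a fast algorithm chooses zᵢ ∈ Aᵢ with dist(zᵢ,zⱼ) ≥ s for all i ≠ j.

*Proof.* Put D = d(d+1)^s and N(d,s) = 3^{2D}. This does not depend on the diameter bound.

A *candidate* is a pair (i,v) with v ∈ Aᵢ. Candidates (i,v) and (j,v′) *conflict* if i ≠ j and dist(v,v′) < s. Each candidate has at most D conflicts, so (B) partitions the conflicts into 2D matchings.

Process these matchings in turn. The conflicts of the current matching between surviving candidates define a multigraph on the indices i. Orient it by (C), and delete the candidate at the head of each edge. An index with a surviving candidates and degree g ≤ a keeps at least a − g + ⌊g/3⌋ ≥ ⌊a/3⌋ of them. At the end no conflict remains, and every index still has a candidate. ∎

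## 3. Matchings that leave a sparse set uncovered

We start with bipartite multigraphs, using weight halving as in Alon [1].

**Lemma 4.** Let K be an auxiliary bipartite multigraph whose left degrees equal r ≥ 1 and whose right degrees are at most r. Let J be an auxiliary graph on the left vertices. A fast algorithm finds a matching of K whose uncovered left vertices form a union of two independent sets of J.

*Proof.* Let d ≥ r bound the degrees of K ∪ J. We apply Lemma 3 and measure sparsity in this fixed graph. Put N₀ = N(d,2).

In each component of K with fewer than N₀ left vertices, Hall's theorem gives a matching covering the left side. Find it by (A) and discard the component.

*Initial weights.* Choose a maximal family of disjoint connected subgraphs of K, each with exactly N₀ left vertices. By Lemma 3, select one left vertex from each so that the selected set Z₁ is independent in J. By maximality, every left vertex x ∉ Z₁ has a path in K to Z₁ of length at most ρ = 2(r+1)N₀. Fix one such path for each x.

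Choose t with q := ⌊2^t/r⌋ ≥ r(r+1)^ρ, and put a = 2^t − rq < r. Give every edge weight q. Along each fixed path, starting at x, alternately add and subtract a. Each edge lies on at most (r+1)^ρ paths, so all weights remain nonnegative. Delete Z₁. The weights now sum to exactly 2^t at each left vertex and to at most 2^t at each right vertex.

*Halving.* We halve these sums t times, deleting a further set Z₂ of left vertices as we go. Set s_t = 2 and, for j = t, …, 1, define

$$L_j=r\bigl(N(d,s_j)+(d+1)^{s_j}\bigr),\qquad s_{j-1}=L_j+2s_j .$$

Initially Z₂ is empty, and after step j it will be sⱼ-sparse.

In step j, pair up the odd-weight edges at each vertex. No edge is left unpaired at a left vertex, and at most one is left unpaired at a right vertex. The pairing decomposes the odd-weight edges into trails. Choose a maximal family of edge-disjoint subtrails with Lⱼ edges each.

Each chosen subtrail contains at least Lⱼ/r distinct left vertices. Since Z₂ is currently s_{j−1}-sparse, at most one of its vertices is at distance less than sⱼ from the subtrail. Hence at least N(d,sⱼ) left vertices of the subtrail are at distance at least sⱼ from Z₂. Use Lemma 3 to select one of these per subtrail, pairwise at distance at least sⱼ. Add them to Z₂ and cut the trails there.

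All trails now have bounded length, and closed trails have even length. Add +1 and −1 alternately along each trail. Then delete the selected vertices and halve all weights. Paired changes cancel. A right vertex with an unpaired edge had an odd sum, so it has room for +1. Thus the left sums are now exactly 2^{t−j}, and the right sums are at most 2^{t−j}.

After step t, the edges of weight 1 form a matching covering all left vertices outside Z₁ ∪ Z₂. ∎

### Alternating trees

We recall Edmonds' alternating trees [13] for a matching M. A tree consists of *inner* vertices and disjoint *blossoms*. The vertices of blossoms are called *outer*.

Each blossom is a connected odd set that is factor-critical: deleting any one of its vertices leaves a graph with a perfect matching. Inside a blossom, M covers all vertices but one, the *base*. The base of the root blossom is uncovered. Every other base is matched to an inner vertex, which is joined by a non-matching edge to a parent blossom. A tree with q blossoms has q−1 inner vertices.

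A tree starts as a single uncovered vertex and changes by two operations.

- *Grow.* If yy′ ∈ M lies outside the tree and y is adjacent to an outer vertex, add y as an inner vertex and {y′} as a blossom.
- *Shrink.* If an edge joins two blossoms of the tree, merge all blossoms and inner vertices on the tree path between them into one blossom.

For every outer vertex v, the vertices of the tree can be rematched among themselves so that only v is uncovered.

### General multigraphs

For a given r, define

$$c(U)=r|U|-2e(U).$$

If all vertices of U have degree at least r, then at least c(U) edges leave U. A *hole* of a matching is an uncovered vertex of degree at least r.

**Lemma 5.** For all r ≥ 2 and s ≥ 1 there is b = b(r,s) ≥ r+2 with the following property. Let H be an auxiliary multigraph with a b-sparse set of *marks*. Suppose that marks have degree at most r+1, that other vertices have degree at most r, and that c(U) ≥ r for every connected odd set U with |U| ≤ b. Then a fast algorithm finds a matching whose holes are at distance at least s from each other and from all marks.

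*Proof.* All distances are measured in H. Put

$$Q=5(r+2)^s+1,\qquad S=10Q+2s,\qquad N=N(r+1,S),\qquad b=\max(N,S+2).$$

Delete one edge at each vertex of degree r+1, obtaining H₀ of maximum degree at most r. The hypothesis on c still holds in H₀. Steps 1 and 2 take place in H₀.

**Step 1: a forest.** Put Λ = (2r+1)^{N²}. Using boundedly many Hopcroft–Karp phases, find a matching M with no augmenting path of length at most 2Λ.

Start a tree at every uncovered vertex and perform N² rounds. In each round, first take every M-edge outside the forest that has an end adjacent to an outer vertex, and grow one tree by it. These growth operations are simultaneous. Then shrink within each tree as long as possible.

Every tree has at most Λ vertices. An edge between outer vertices of different trees would give an augmenting path inside those two trees, which is impossible. So at the end of each round, no edge joins two different blossoms.

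The *time* of an outer vertex is the round in which it became outer, with roots having time 0. The neighbors of a vertex of time t < N² are all in the forest after round t+1.

*Claim: the times in each blossom form an interval of integers.*

Suppose an inner vertex y is added in round t. Its mate has time t. The outer vertex to which y is attached has time exactly t−1, since otherwise y would have entered the forest earlier. Hence, by induction, the time intervals of a parent blossom and a child blossom have an interval as their union.

A shrink in round t merges blossoms along a tree path and gives time t to the inner vertices on that path. One end of the shrinking edge already has time t, since otherwise both ends would have been in one blossom after round t−1. So the merged times again form an interval. This proves the claim.

**Step 2: moving the uncovered vertices.** Form a bipartite multigraph K as follows. Its left vertices are the final blossoms X such that |X| < N and all vertices of X have degree r in H₀. Its right side is a copy of V(H₀). At least r edges leave each such X. Choose r of them, and use them to join X to their ends outside X. Right degrees are at most r.

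Let J join two left blossoms when their bases are at distance less than S. Lemma 4 gives a matching σ of K.

From each root blossom X₀, build a sequence X₀, y₁, X₁, y₂, …. If i < N and σ covers Xᵢ, let y_{i+1} be its σ-partner, and let X_{i+1} be the blossom whose base is the M-mate of y_{i+1}. Otherwise stop.

To see that this is well defined, assume inductively that Xᵢ has a vertex of time at most iN. By the claim, all times in Xᵢ are less than (i+1)N. So y_{i+1} entered the forest by round (i+1)N ≤ N². It is still inner at the end, because no edge joins different blossoms. Its mate is therefore the base of a final blossom and has time at most (i+1)N.

The blossom X_{i+1} determines y_{i+1}, which determines Xᵢ, and root blossoms have no predecessor. Hence the sequences have no repetitions and are pairwise disjoint.

For any i and any v ∈ Xᵢ, we can rematch X₀ ∪ {y₁} ∪ ⋯ ∪ Xᵢ so that only v is uncovered. To do so, use the σ-edges to y₁, …, yᵢ and factor-criticality. We choose v in each sequence as follows.

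- If the last blossom contains a vertex of H₀-degree less than r, choose that vertex.
- If the last blossom is a left vertex missed by σ, choose its base.
- Otherwise the sequence has N+1 blossoms, or its last blossom has at least N vertices. In both cases its blossoms contain at least N vertices in total. Choose v by Lemma 3, so that the vertices chosen in this case are S-sparse.

After rematching, the uncovered vertices of H₀-degree r lie in three S-sparse sets. Any other hole in H is the unmarked end of a deleted edge, and these ends are also S-sparse. So the holes in H are partitioned into four S-sparse classes.

**Step 3: separating the classes.** We now work in H. Process the four classes in turn, treating the remaining holes of one class simultaneously. From each such hole, build a new alternating tree, one operation at a time, until one of the following happens:

1. an outer vertex has degree less than r;
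2. an outer vertex is adjacent to an uncovered vertex outside the tree;
3. there are at least Q outer vertices.

The tree always has at most 2Q+1 vertices, so it contains at most one mark. Suppose the search gets stuck with q blossoms before any of these events. Each blossom sends at least r edges to the q−1 inner vertices. Thus qr ≤ (q−1)r+1, contradicting r ≥ 2.

In cases 1 and 2, rematching or augmenting removes the hole and creates no new one. In case 3 we move the hole to an outer vertex at distance at least s from all marks and all current holes.

Such a vertex exists. Each hole moves at most once, by distance at most 2Q, so holes of one class remain at distance at least S − 4Q > 2Q+2s. Hence at most one mark and at most four holes are at distance less than s from the tree. They exclude at most 5(r+2)^s < Q vertices.

Searches from the same class are disjoint, and their new holes are at distance at least s from each other. After all four classes have been processed, the holes are as required. ∎

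## 4. Contracting odd sets

A *quotient* of G is a multigraph H of the following form. Its vertices are the parts of a partition of V(G) into connected sets of bounded size. Its edges are some of the edges of G that join different parts.

A *near-coloring* of H is an edge-coloring that is proper in G and in which, at each vertex of H, at most one pair of edges has equal colors. Such a pair is called a *repeat* at that vertex.

A *k-instance* consists of a quotient H and a set of *protected* vertices such that:

- **(I1)** All degrees are at most k, and protected vertices have degree less than k.
- **(I2)** 2e(U) ≤ k(|U|−1) for every odd set U.

Vertices of degree k are *tight*. The *marks* are the tight vertices and the protected vertices. A *solution* is a near-coloring with colors 1, …, k and no repeat at a protected vertex.

**Observation 6.** Suppose all degrees are at most k and the tight vertices are (k+1)-sparse. Then it suffices to check (I2) on connected odd sets of size at most k.

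*Proof.* The quantity g(U) = k|U| − 2e(U) is additive over components and is at least the number of non-tight vertices in U. Condition (I2) says that g(U) ≥ k. Every odd set has an odd component. A connected set with more than k vertices has a connected subset of size k+1, and so contains k non-tight vertices. ∎

For W ⊆ V(H), let B_W be H[W] together with a new vertex w, to which all edges leaving W are redirected.

**Lemma 7.** In a k-instance, let W contain at most one tight vertex. Suppose that at most k−2 edges leave W and that B_W satisfies (I2). Let the leaving edges be precolored from {1, …, k}, properly in G, so that either

- (a) their colors are distinct, or
- (b) exactly one pair of them has equal colors, and W has no tight vertex.

Then the precoloring extends to the edges inside W, properly in G, with at most one repeat in W. In case (a), if W has no tight vertex, no repeat is needed.

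*Proof.* Write B = B_W. Since colors can be permuted, it suffices to color B with the prescribed pattern of equalities at w. If W has no tight vertex, the Goldberg–Seymour theorem gives a proper k-edge-coloring of B. This proves the last assertion.

Call a partial coloring of B *good* if it is proper at all vertices of W, has the prescribed pattern at w, and leaves exactly one edge uncolored, that edge lying inside W.

**Parallel edges.** *If the uncolored edge of a good coloring has a parallel edge, we can finish.*

Let these two edges join X and Y, and let δ be the color of the colored one. Since G is simple, the two edges have different endpoints in G within at least one of X and Y, say within Y. Let γ be a color missing at X. At most one edge at Y has color γ, so one of the two endpoints in Y is incident with no γ-edge. Give γ to the parallel edge at that endpoint, and give δ to the other one. The result is proper in G, and its only possible repeat is at Y.

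**A starting coloring.** In each remaining case we either finish directly or construct a good coloring with an uncolored edge e₀ = xy₀.

*Case (a), with a tight vertex u.* If some edge inside W at u has a parallel edge, take it as e₀. Otherwise, let μ be the number of edges between u and w. Then u has k−μ distinct neighbors in W, while w has at most k−2−μ other edges. So some neighbor x ∈ W of u is not adjacent to w, and we take e₀ = xu. In both situations put y₀ = u. The multigraph B − e₀ has maximum degree at most k−1, so the Goldberg–Seymour theorem gives a proper k-edge-coloring φ of it.

*Case (b).* Let e = wx and f = wx′ be the edges that must have equal colors. Take a proper k-edge-coloring φ of B, and put α = φ(e) and β = φ(f).

If x = x′, recolor e with β. This finishes with one repeat at x, which is proper in G because the precoloring is. If the αβ-component containing w is a path, swap α and β on the part of it that starts at w with e. This also finishes.

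Otherwise x ≠ x′ and that component is a cycle C. Let e₀ = xy₀ be the β-edge at x, which lies inside W. Uncolor e₀ and recolor e with β. This coloring is good, and **α is now missing at both x and w**.

**The fan.** For each v ∈ W, fix a color m(v) missing at v under φ. It is still missing in the current coloring. In case (b), m(x) ∉ {α,β}, because x lies on C.

Following Vizing, we construct edges eᵢ = xyᵢ such that e_{i+1} has color m(yᵢ). To *shift to i* means to give e_h the color m(y_h) for every h < i and to uncolor eᵢ. At step i, apply the first applicable rule below. If none applies, let e_{i+1} be the edge at x with color m(yᵢ), and continue.

1. *yᵢ = w.* This happens only in case (b): in case (a), either rule 2 applies at i = 0 or x is not adjacent to w. Shift to i and color eᵢ with α.

2. *eᵢ has a parallel edge.* Shift to i and finish as above.

3. *m(yᵢ) is missing at x.* Shift to i and color eᵢ with m(yᵢ).

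4. *We are in case (b) and m(yᵢ) = β.* Then yᵢ is not on C, so the αβ-path starting at yᵢ avoids C, and in particular avoids x and w. Swap its colors. Now yᵢ misses α. Shift to i and color eᵢ with α.

5. *m(yᵢ) = m(yⱼ) for some j < i.* Put γ = m(x) and δ = m(yᵢ). These colors differ, and in case (b) neither is α or β. The γδ-edges therefore form paths and cycles in B. The vertices x, yⱼ and yᵢ each have at most one such edge, so they do not all lie in one component. Let l = j if yⱼ is outside the component of x, and let l = i otherwise. Swap γ and δ on the component of y_l, shift to l, and color e_l with γ.

On reaching step i, the colors m(y₀), …, m(y_{i−1}) are distinct and present at x. In case (b) they also differ from α and β. Hence the edges e₀, …, eᵢ are distinct, and the process terminates. By rule 2, the vertices y₀, …, yᵢ are distinct too.

The swaps in rules 4 and 5 change no edge at x. They also leave m(y_h) missing at y_h for every h used in the subsequent shift. Indeed, m(y_h) is one of the swapped colors only when h = j and l = i in rule 5, and then yⱼ is outside the swapped component. So every shift is valid.

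Finally, the pattern at w is preserved. Rule 1 replaces a color other than β by the unused color α. Rule 5 swaps two colors that each occur at most once at w. The other rules change no edge at w. ∎

For a k-instance put r = k−1, and define c(U) as in Section 3. Note that c is additive over components and that c(U) ≡ r (mod 2) for odd U. Call the instance *(i,b)-clean* if its marks are b-sparse and c(U) ≥ i for every connected odd set U of size at most b.

**Lemma 8.** Let b ≥ k+1 and i < r. A fast algorithm transforms any (i,b²)-clean k-instance H into an (i+1,b)-clean k-instance H′. Another fast algorithm transforms any solution of H′ into a solution of H.

*Proof.* Choose a maximal family of disjoint connected odd sets W with |W| ≤ b and c(W) = i. If the family is nonempty, then i ≡ r (mod 2), so i ≤ r−2. Each W contains at most one mark, so at most c(W)+1 ≤ k−2 edges leave it.

Form H′ by contracting each W to a new vertex and deleting loops. New vertices are not tight. Protect a new vertex if its set W contains a mark, and leave the status of all other vertices unchanged.

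*H′ is an (i+1,b)-clean instance.* A connected set U′ of at most b vertices in H′ has a connected preimage U of at most b² vertices. Hence the marks of H′ are b-sparse.

Suppose in addition that U′ is odd and contains t new vertices. Then U is odd, and

$$c_{H'}(U')=c_H(U)+t(r-i).$$

If t ≥ 1, this is at least r ≥ i+1. If t = 0, it exceeds i by maximality of the family.

Condition (I2) for U′ reads c(U′) + |U′| ≥ k. It follows from the bound above when t ≥ 1, and is inherited from H when t = 0. Observation 6 then gives (I2) for all odd sets.

*Each B_W satisfies (I2).* Odd subsets of W inherit (I2) from H. Consider a set A ∪ {w}, where A ⊂ W is nonempty and of even size, and put Y = W∖A.

The odd set Y has an odd component, on which c ≥ i. Its other components together contribute at least −1, since W has at most one tight vertex. Thus c(Y) ≥ i−1, and by parity c(Y) ≥ i = c(W). Since c(W) = c(A) + c(Y) − 2e(A,Y), we obtain c(A) ≤ 2e(A,Y).

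Summing degrees over A gives e(A,Y) + e(A,w) ≤ c(A)+1. Hence 2e(A,w) ≤ c(A)+2, and

$$2e(A\cup\{w\})=2e(A)+2e(A,w)\le r|A|+2\le k|A|.$$

*Lifting a solution.* A solution of H′ colors all edges leaving each W, with at most one equal pair. If W contains a mark, its new vertex is protected, so these colors are distinct. Lemma 7 therefore applies to every W.

If W contains a protected vertex, then it contains no tight vertex and its leaving colors are distinct, so no repeat is created in W. The sets W are disjoint and of bounded size. All the extensions can thus be found simultaneously by exhaustive search. ∎

## 5. Proof of Theorem 1

**Proposition 9.** For every k ≥ 2 there is R_k such that a fast algorithm solves every k-instance whose marks are R_k-sparse.

*Proof.* We use induction on k. For k = 2, take R₂ = 2. Every component is then a path with at most two edges, and we color it properly.

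Let k ≥ 3, and put

$$r=k-1,\qquad s=\max(R_r,k),\qquad b=b(r,s),\qquad R_k=b^{2^k},$$

where b(r,s) comes from Lemma 5. In particular b ≥ k+1.

A connected set of at most R_k vertices contains at most one tight vertex, so the instance is (−1,R_k)-clean. Apply Lemma 8 for the k values i = −1, 0, …, r−1. It remains to solve an (r,b)-clean k-instance H.

Let M be the matching given by Lemma 5. No mark is a hole. Hence M covers every tight vertex and every protected vertex of degree r. So H − M has maximum degree at most r, and its protected vertices have degree less than r. Its vertices of degree r are exactly the old tight vertices and the holes. Together with the protected vertices, these form an s-sparse set.

Every connected odd set U of at most r vertices in H − M is also connected in H, and so satisfies

$$2e_{H-M}(U)\le r|U|-c_H(U)\le r(|U|-1).$$

By Observation 6, H − M is an r-instance with R_r-sparse marks. Solve it by induction, and give color k to M. Since M is a matching of H, this creates no repeat and keeps the coloring proper in G. ∎

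Now assume Δ ≥ 1, and take H = G with singleton parts, k = Δ+1, and no protected vertices. There are no tight vertices. Since G is simple, every odd set U satisfies

$$2e(U)\le |U|\min(\Delta,|U|-1)\le(\Delta+1)(|U|-1).$$

So G is a k-instance without marks, and Proposition 9 solves it by a fast algorithm. By definition, a solution is a proper (Δ+1)-edge-coloring of G. Lemma 2 gives the three running times. ∎
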